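# Greenberg's nonvanishing conjecture and Heegner cycles in Hida families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three unconditional statements about the self-dual specializations of a non-CM Hida family, each with finitely many exceptions. Specializations with root number $+1$ have nonzero central value. Those of weight two have analytic rank at most one. Those of higher weight and trivial character have Heegner cycles with nonzero $p$-adic Abel–Jacobi image. This proves Howard's horizontal nonvanishing conjecture. It also removes the Abel–Jacobi hypothesis, the initial rank one hypothesis and residual irreducibility from Vigni's theorem on analytic rank one in Hida families. Along the way we show that $L(f,k/2)\ne0$ for every level one cuspidal eigenform of weight $k\equiv0\pmod 4$.

## 1. Introduction

Unless stated otherwise, newforms are cuspidal, of even weight and of trivial character. For a newform $f$ of weight $k$, write $N_f$ for its level, $\varepsilon(f)$ for its root number and $r(f)=\operatorname{ord}_{s=k/2}L(f,s)$. Whenever a prime $p$ is fixed, we fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$.

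Let $p\nmid N$ be an odd prime. Let $\mathbf f\in\mathcal R[[q]]$ be a primitive Hida family of tame level $N$ whose character is trivial at $N$. Here $\mathcal R$ is a domain, finite and flat over $\mathbb Z_p[[1+p\mathbb Z_p]]$. An arithmetic point $P:\mathcal R\to\overline{\mathbb Q}_p$ of weight $\kappa$ gives an eigenform $f_P$ whose character $\psi_P$ has $p$-power conductor.

The weight character $[\,\cdot\,]:\mathbb Z_p^\times\to\mathcal R^\times$ satisfies $P([z])=z^{\kappa-2}\psi_P(z)$. It has two continuous square roots; let $\Theta$ be either one. For even $\kappa$, write $P(\Theta(z))=z^{\kappa/2-1}\theta_P(z)$. The *self-dual specialization* $f_P^\dagger$ is the newform attached to $f_P\otimes\theta_P^{-1}$. If $\psi_P=1$ and $\kappa\geq4$, we identify $f_P$ with its newform of level $N$. This newform equals $f_P^\dagger$ for one of the two choices of $\Theta$.

Greenberg [Gr] conjectured that $r(f_P^\dagger)\le1$ for all but finitely many $P$.

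### Previous results

For non-CM families, the known general results propagate nonvanishing from a point where it is assumed.

* If one central value is nonzero, then almost all are, apart from trivial-zero phenomena. This follows from the Mazur–Kitagawa $p$-adic $L$-function; see [Ho2].
* Howard [Ho2] proved that if one generic weight two specialization has analytic rank one, then almost all weight two specializations do. He conjectured that his big Heegner point is always non-torsion [Ho1, Conjecture 3.4.1]. This is still a hypothesis in the recent paper [DLVZ].
* Vigni [V2], extending [V1], starts from a non-CM newform $f$ of weight $k\geq4$ and obtains analytic rank one for almost all specializations of trivial character (see the remark below). He assumes:
  * (i) $r(f)=1$;
  * (ii) the residual representation is irreducible;
  * (iii) the $p$-adic Abel–Jacobi map is injective on the line spanned by the Heegner cycle of $f$;
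  * (iv) S.-W. Zhang's height pairings on Heegner cycles are positive definite.

### New results

We remove (i), (ii) and (iii). Write $z_{h,K}$ for the Heegner cycle of a newform $h$ over $K$.

**Theorem A.** *Suppose that $\mathbf f$ does not have complex multiplication.*

1. *For all but finitely many $P$ of even weight, $\varepsilon(f_P^\dagger)=+1$ implies $r(f_P^\dagger)=0$.*
2. *For all but finitely many $P$ of weight two, $r(f_P^\dagger)\le1$.*
3. *Let $K$ be any imaginary quadratic field in which all primes dividing $2Np$ split. For all but finitely many specializations $h$ of weight $\geq4$ and trivial character, $\mathrm{AJ}_p(z_{h,K})\neq0$, even after localization at a prime above $p$.*
4. *Assume (iv) for one such $K$, in the weights occurring in (3). Then $r(h)=(1-\varepsilon(h))/2$ for all but finitely many specializations $h$ of trivial character.*

Parts (1)–(3) are unconditional. I do not remove (iv). It is needed only to pass from a nonzero cycle to a nonzero derivative, in weight $\geq4$ and root number $-1$.

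**Corollary B (Howard's conjecture).** *Let $\mathbf f$ be non-CM and assume Howard's standing hypotheses: $p\nmid6N\varphi(N)$, and the residual representation is absolutely irreducible. Let $K$ be imaginary quadratic, of discriminant prime to $Np$, with all primes dividing $N$ split. Then the big Heegner point $\mathfrak Z\in H^1(K,\mathbf T^\dagger)$ is not $\mathcal R$-torsion.*

By [Ho1, Corollary 3.4.3], this gives Greenberg's conjecture on generic Selmer ranks for these families.

The proofs rest on the following theorem.

**Theorem C.**

1. *If $N_f$ is a power of $2$ (possibly $1$) and $\varepsilon(f)=+1$, then $L(f,k/2)\ne0$.*
2. *For every $N$, there are $O_N(X)$ newforms of level $N$ and weight $k\le X$ with $\varepsilon(f)=+1$ and $L(f,k/2)=0$.*
3. *For every prime $p\nmid N$, there are $O_{N,p}(p^n)$ weight two newforms $g$ of level dividing $Np^{2n}$ with $r(g)\geq2$.*

The total numbers of newforms in (2) and (3) have order $X^2$ and $p^{2n}$. To my knowledge, only positive proportions of nonvanishing were known in such families; see [IS] and [BF].

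**Remark.** For fixed $\Theta$, the sign $\varepsilon(f_P^\dagger)$ is constant in weights $>2$ (see [Ho1, Proposition 2.3.6]). The two choices of $\Theta$ differ by the Legendre symbol. Hence specializations of trivial character and weights $k,\kappa\geq4$ satisfy
$$\varepsilon(f_\kappa)=\left(\tfrac{-N}{p}\right)^{(\kappa-k)/(p-1)}\varepsilon(f_k).$$
If $\varepsilon(f_k)=-1$, Theorem A(4) gives rank one for almost all $\kappa\equiv k\pmod{2(p-1)}$. On the other class it gives rank one if $\left(\frac{-N}p\right)=1$, and rank zero otherwise. In the latter case the statement in [V2] must be restricted to the first class.

### Method

We construct an ideal $J$ in the full, non-ordinary, $p$-adic Hecke algebra. In weight two it cuts out exactly the forms of rank $\geq2$ (§3). In every weight it vanishes at the forms of positive even rank (§4). An induction on the level, changing $p$ at each step, shows that completed homology modulo $J$ is torsion over the Iwasawa algebra of $\mathrm{PGL}_2(\mathbb Z_p)$ (§§5–6). This leaves too few forms of rank $\geq2$ to contain the large Galois orbits that Hida found in non-CM families (§7).

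Several ideas are borrowed.

* Evaluating depleted $q$-expansions at CM points comes from [BDP1], [LZZ] and [KrL].
* Identity (3.2) below is a form of the Gross–Kohnen–Zagier proportionality.
* Counting with Iwasawa modules follows Harris [Ha] and Calegari–Emerton [CE]. Marshall and W. Fu used it in the weight aspect.
* The induction imitates Khare and Wintenberger's "killing ramification".
* Using Galois conjugates to prove nonvanishing goes back to Rohrlich.

## 2. Results used

For a fundamental discriminant $d$, with $d=1$ allowed, let $\chi_d$ be its character. If $(d,N_f)=1$, then $\varepsilon(f\otimes\chi_d)=\chi_d(-N_f)\varepsilon(f)$. For $g$ of weight two, $A_g$ denotes its modular abelian variety. For $h\in S_2(\Gamma_0(M))$, let $\log_h$ be the $p$-adic logarithm on $J_0(M)(\overline{\mathbb Q}_p)$ paired with $h\,dq/q$.

**(R1)** [BFH, p. 543]. Let $f$ be a newform and $S$ a finite set of primes containing those dividing $N_f$. There are fundamental discriminants $d,d'$, of signs $\varepsilon(f)$ and $-\varepsilon(f)$, such that $\chi_d=\chi_{d'}=1$ on $S$, $r(f\otimes\chi_d)=0$ and $r(f\otimes\chi_{d'})=1$.

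**(R2)** [GZ, Theorem I.6.3]. Let $g$ have weight two. Let $D>0>E$ be coprime odd fundamental discriminants with $DE<-4$, such that all primes dividing $N_g$ split in $\mathbb Q(\sqrt{DE})$. Let $y\in J_0(N_g)$ be the sum of the Heegner points $x-\infty$ over the class group, weighted by the genus character of $(D,E)$. Its $g$-component has absolute Néron–Tate height
$$\hat h(y^g)=c_g\sqrt{|DE|}\;\frac{d}{ds}\Big[L(g\otimes\chi_D,s)L(g\otimes\chi_E,s)\Big]_{s=1},$$
where $c_g>0$ depends only on $g$.

**(R3)** [GZ], [KoL]. If $g$ has weight two and $r(g)=1$, then $A_g(\mathbb Q)\otimes\mathbb Q$ has dimension one over the Hecke field $\mathbb Q(g)$.

**(R4)** [BSW, Theorem 1.1]. If $y\in J_0(N_g)(\overline{\mathbb Q})$ has non-torsion image in $A_g$, then $\log_g y\neq0$. This is a consequence of the $p$-adic analytic subgroup theorem.

**(R5)** [Hi1], [Hi2]. In a non-CM Hida family, the degree
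$$d_P=[\mathbb Q(\mu_{p^\infty},f_P):\mathbb Q(\mu_{p^\infty})]$$
is unbounded on every infinite set of arithmetic points of fixed weight.

Other quoted results are stated where they are used.

## 3. Heegner elements of the Hecke algebra

In §§3–6, $p$ is any prime, including $2$, and $p\nmid N$. We call a newform *admissible* if its level divides $Np^r$ for some $r$.

Let $\mathcal H=\mathbb Z_p[t_\ell:\ell\nmid Np]$ be the abstract Hecke algebra. Define $t_m$ for $(m,Np)=1$ by the weight two Hecke relations. An admissible $f$ of weight $k$ gives a character
$$\lambda_f:\mathcal H\to\overline{\mathbb Z}_p,\qquad t_m\mapsto m^{1-k/2}a_m(f).$$
For $r\geq1$, let $\mathbb T_r$ be the image of $\mathcal H$ acting on $M_2(\Gamma_0(Np^r),\mathbb Q_p)$. It is reduced, and finite and flat over $\mathbb Z_p$. Put $\mathbb T=\varprojlim\mathbb T_r$.

### $p$-adic modular functions

Let $\mathfrak X=\operatorname{Spf}V$ be the ordinary locus, including the cusps, in the $p$-adic completion of $X_0(N^2)$. We use the following standard facts [Ka].

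* The $q$-expansion map is injective on $V$ and on $V/pV$.
* Suppose $h=\sum_{p\nmid m}b_mq^m\in M_2(\Gamma_0(N^2p^r))$ has coefficients in a finite extension $\mathcal O$ of $\mathbb Z_p$. Then $F_h=\sum m^{-1}b_mq^m$ lies in $V\otimes\mathcal O$. It is the limit of $(q\,d/dq)^{(p-1)p^j-1}h$.
* The canonical subgroup gives a section $s:\mathfrak X^{\rm rig}\to X_0(N^2p^r)^{\rm rig}$ compatible with $q$-expansions.

**Lemma 3.1** (compare [LZZ]). *If $h$ as above is cuspidal, then $F_h(x)=\log_h(s(x)-\infty)$ at every point $x$ of good ordinary reduction.*

*Proof.* Let $\delta(x)$ be the difference. By $q$-expansions, $dF_h=s^*(h\,dq/q)$. On an open disc in a curve, the abelian integral is computed by termwise integration [KRZ, §3]. So $\delta$ is constant on residue discs.

We have $U_p(s(x))=\sum_{j=1}^ps(y_j)$, where the $y_j$ are the quotients of $x$ by its non-canonical subgroups of order $p$. These subgroups have the same étale reduction, so the $y_j$ lie in one residue disc. Every non-cuspidal residue disc arises in this way.

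Since $U_ph=0$ and $U_p(\infty)=p\infty$, we have $\sum_j\log_h(s(y_j)-\infty)=0$. Also $\sum_jF_h(y_j)=p(U_pF_h)(x)=0$. Thus $p\,\delta(y_1)=0$. ∎

Consider the series
$$\mathbf F=\sum_{(m,Np)=1}m^{-1}t_mq^m.$$
For each linear form $\alpha:\mathbb T_r\to\mathbb Z_p$, the series $\sum\alpha(t_m)q^m$ is a linear combination of eigenforms with the coefficients of index not prime to $Np$ removed. It therefore lies in $M_2(\Gamma_0(N^2p^{r+1}))$. Hence $\mathbf F$ defines compatible elements of $V\otimes\mathbb T_r$.

### The elements $\mathcal L_{D,E}$

Let $\mathcal D^\pm$ be the set of fundamental discriminants $d$ of sign $\pm$ with $\chi_d(\ell)=1$ for all $\ell\mid2Np$. In particular $1\in\mathcal D^+$. Take coprime $D\in\mathcal D^+$ and $E\in\mathcal D^-$. Let $K=\mathbb Q(\sqrt{DE})$, and let $\chi$ be the genus character of $(D,E)$.

Choose a prime $\mathfrak l$ of $K$ above each $\ell\mid Np$. Above $p$, take the prime $\mathfrak p$ given by $K\subset\overline{\mathbb Q}_p$. Then $\chi(\mathfrak l)=\chi_D(\ell)=1$.

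For $M$ divisible only by primes dividing $Np$, put $\mathfrak M=\prod\mathfrak l^{v_\ell(M)}$ and
$$x_M(\mathfrak a)=(\mathbb C/\mathfrak a,\ \mathfrak M^{-1}\mathfrak a/\mathfrak a)\in X_0(M),\qquad y_M=\sum_{\mathfrak a\in\operatorname{Pic}\mathcal O_K}\chi(\mathfrak a)\big(x_M(\mathfrak a)-\infty\big).$$
The $\mathfrak p^r$-torsion is the canonical subgroup, so $s(x_{N^2}(\mathfrak a))=x_{N^2p^r}(\mathfrak a)$.

The points $x_{N^2}(\mathfrak a)$ of $\mathfrak X$ are defined over an unramified extension of $\mathbb Z_p$. Frobenius permutes them and preserves $\chi(\mathfrak a)$. We may therefore define
$$\mathcal L_{D,E}=\sum_{\mathfrak a}\chi(\mathfrak a)\,\mathbf F(x_{N^2}(\mathfrak a))\in\mathbb T,\qquad \mathcal L_E=\mathcal L_{1,E},\qquad J=(\mathcal L_E:E\in\mathcal D^-)\subset\mathbb T.$$

**Proposition 3.2.** *Let $g$ be admissible of weight two.*

(a) *We have*
$$\lambda_g(\mathcal L_E)\neq0\iff r(g)+r(g\otimes\chi_E)=1.\tag{3.1}$$

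(b) *$\lambda_g(J)\neq0$ if and only if $r(g)\le1$. This condition is invariant under Galois conjugation of $g$.*

(c) *We have*
$$\lambda_g(\mathcal L_E)^2\sqrt D\,L(g\otimes\chi_D,1)=\lambda_g(\mathcal L_{D,E})^2L(g,1).\tag{3.2}$$

*Proof.* Let $\sum_dc_dd^{-s}$ be the product of the inverse Euler factors of $L(g,s)$ at the primes dividing $Np$. Then
$$\sum_{(m,Np)=1}a_m(g)q^m=\sum_dc_dg(dz).$$
The number $C=\sum c_d/d$ is nonzero, because the reciprocal roots at $\ell$ have absolute value at most $\sqrt\ell$.

For large $r$, the degeneracy map $z\mapsto dz$ from $X_0(N^2p^r)$ to $X_0(N_g)$ sends $x_{N^2p^r}(\mathfrak a)$ to $x_{N_g}(\mathfrak a\mathfrak d^{-1})$, where $\mathfrak d=\prod\mathfrak l^{v_\ell(d)}$. As $\chi(\mathfrak d)=1$, it sends $y_{N^2p^r}$ to $y_{N_g}$. It pulls $g\,dq/q$ back to $d\cdot g(dz)\,dq/q$. Write $y_{D,E}$ for the $g$-component of $y_{N_g}$. Lemma 3.1 gives
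$$\lambda_g(\mathcal L_{D,E})=C\log_g(y_{D,E}).\tag{3.3}$$

By (R4) and (R2), each side of (3.1) is equivalent to the Heegner point for $D=1$ being non-torsion in $A_g$. This proves (a), and shows that the condition depends only on $A_g$. Part (b) follows by (R1).

For (c), both sides vanish if $\varepsilon(g)=-1$. So let $\varepsilon(g)=+1$. Then $L(g\otimes\chi_E,1)=0$, and
$$\hat h(y_{D,E})=c_g\sqrt{|DE|}\,L(g\otimes\chi_D,1)L'(g\otimes\chi_E,1).\tag{3.4}$$
If $L'(g\otimes\chi_E,1)=0$, then $y_{D,E}=y_{1,E}=0$, and (c) follows from (3.3).

Suppose instead that $r(g\otimes\chi_E)=1$. The group $G_K$ acts on $y_{D,E}$ through $\chi$. Complex conjugation sends $x_M(\mathfrak a)$ to $w_Mx_M(\bar{\mathfrak a}\mathfrak M)$, and cuspidal divisors are torsion. So complex conjugation acts on $y_{D,E}$ as $w_{N_g}$ does, namely by $-\varepsilon(g)=-1$. Thus $G_{\mathbb Q}$ acts through the odd extension of $\chi$, which is $\chi_E$.

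By (R3) applied to $g\otimes\chi_E$, both $y_{1,E}$ and $y_{D,E}$ lie on one $\mathbb Q(g)$-line. Write them as $b_1y$ and $b_Dy$, with $y\neq0$ and $b_1,b_D\in\mathbb Q(g)\subset\mathbb R$. By (3.4),
$$b_1^2\sqrt D\,L(g\otimes\chi_D,1)=b_D^2L(g,1).$$
Multiplying by $(C\log_gy)^2$ gives (3.2). ∎

## 4. From weight two to all weights

### Completed modular symbols

Put $G=\mathrm{PGL}_2(\mathbb Z_p)$ and $\Lambda=\mathbb Z_p[[G]]$. Let $T\subset G$ be the diagonal torus and $G_n$ the kernel of reduction modulo $p^n$. Let $\Delta_0$ be the group of degree zero divisors on $\mathbb P^1(\mathbb Q)$, and write $\{a,b\}=[b]-[a]$.

For $Q\mid N$, let $\Gamma\subset G$ be the image of $\Gamma_0(Q)$. Define the finitely generated left $\Lambda$-module
$$\widetilde M=\Lambda\otimes_{\mathbb Z[\Gamma]}\Delta_0.$$
The rule $\alpha\otimes\delta\mapsto\sum_i\alpha\gamma_i^{-1}\otimes\gamma_i\delta$ defines commuting $\Lambda$-linear operators $t_\ell$, $w$ and $\iota$. For $t_\ell$, the $\gamma_i$ are the usual coset representatives. For the involutions $w$ and $\iota$, use the single matrices $\left(\begin{smallmatrix}0&-1\\Q&0\end{smallmatrix}\right)$ and $\operatorname{diag}(-1,1)$. Put
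$$M_Q=\widetilde M/(\iota-1)\widetilde M.$$

For $\Gamma'\subset\mathrm{PSL}_2(\mathbb Z)$ of finite index, Manin's presentation shows that $(\Delta_0)_{\Gamma'}$ surjects onto $H_1(X_{\Gamma'},\text{cusps};\mathbb Z)$. The kernel is killed by $6$, and is zero if $\Gamma'$ is torsion-free. This gives two descriptions of coinvariants, for $n\geq2$.

**(M1)** The module $\widetilde M_{G_n}$ is $\mathbb Z_p$-free. Its dual is $H^1_c$ of the modular curve for $\mathrm{PGL}_2$ of level $K_0(Q)G_n$. By Eichler–Shimura, $\mathcal H$ acts semisimply on $\widetilde M_{G_n}[1/p]$, through eigensystems occurring in $M_2(\Gamma_0(Qp^r))$ for large $r$. Hence the action of $\mathcal H$ on $\widetilde M=\varprojlim\widetilde M_{G_n}$ extends continuously to $\mathbb T$.

Moreover, let $g$ be a weight two newform of level dividing $Qp^\infty$, with local representation $\pi_{g,p}$. Then $\operatorname{Hom}_{G_n}(M_Q,\overline{\mathbb Q}_p)$ contains a copy of $\pi_{g,p}^{G_n}$ on which $\mathbb T$ acts through $\lambda_g$.

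**(M2)** We have $G=TG_n\Gamma$, and $z\mapsto z/p^n$ conjugates $\Gamma\cap TG_n$ to $\Gamma_0(Qp^{2n})$. This gives a Hecke-equivariant surjection
$$\widetilde M_{TG_n}\longrightarrow H_1(X_0(Qp^{2n}),\text{cusps};\mathbb Z_p)$$
whose kernel is killed by $6$.

Put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. For $D\in\mathcal D^+$, define
$$e_D=\sum_{b\bmod D}\chi_D(b)\,u(-b/D)\otimes\{b/D,\infty\}\in\widetilde M.$$
Each term depends only on $b$ modulo $D$, and $e_1=1\otimes\{0,\infty\}$. Fix a prime $\ell\nmid Np$ and put $\eta=t_\ell-\ell-1$. By Deligne's bound, $\lambda_f(\eta)\neq0$ for every admissible $f$.

**Lemma 4.1.** *Let $n\geq2$.*

(a) *Every $\mathbb Z_p$-linear map from $\widetilde M_{TG_n}/J\widetilde M_{TG_n}$ to a torsion-free module kills $\eta e_1$.*

(b) *The element $6\eta(\mathcal L_E^2e_D-\mathcal L_{D,E}^2e_1)$ is zero in $\widetilde M_{TG_n}$.*

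*Proof.* Choose the representatives $b$ divisible by $p^n$, so that $u(-b/D)\in G_n$. Since $\chi_D(p)=1$, the map (M2) sends $e_D$ to $\sum_b\chi_D(b)\{b/D,\infty\}$.

This class is fixed by complex conjugation. All the cusps $b/D$ are equivalent to $0$, and $\eta$ kills the cusps $0$ and $\infty$. Hence $\eta e_D$ maps into $H_1(X_0(Qp^{2n}),\overline{\mathbb Q}_p)^+$. This space is a semisimple $\mathbb T$-module, dual to $S_2(\Gamma_0(Qp^{2n}))$.

The space of cusp forms is spanned by the $g(dz)$ with $g$ a newform and $dN_g\mid Qp^{2n}$. Since $\chi_D(d)=1$,
$$\int_{e_D}g(dz)\frac{dq}q=-d^{-1}\sqrt D\,L(g\otimes\chi_D,1).$$
Part (b) now follows from (3.2) and (M2).

The $g$-component of $\eta e_1$ vanishes unless $L(g,1)\neq0$. In that case $\lambda_g(J)\ne0$ by Proposition 3.2(b). So $\eta e_1\in J\widetilde M_{TG_n}\otimes\overline{\mathbb Q}_p$, which gives (a). ∎

### Higher weight symbols

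For even $k\geq2$, let $G$ act on the right on polynomials over $\mathbb Q_p$ of degree $\le k-2$ by
$$(R|\gamma)(z)=\det(\gamma)^{1-k/2}(cz+d)^{k-2}R(\gamma z).$$
Let $W_k$ be the dual left representation. Evaluation at $z^{k/2-1}$ is a $T$-invariant linear form $\mu$ on $W_k$.

Let $f$ be a newform of weight $k$ and level dividing $Qp^a$. Let $I_a\subset G$ be the subgroup of matrices that are upper triangular modulo $p^a$. Since $G=I_a\Gamma$, the modular symbol
$$\{x,y\}\longmapsto\Big(R\mapsto\int_x^yf(z)R(z)\,dz\Big)$$
extends to a continuous $I_a$-equivariant map $\phi_f:\widetilde M\to W_k\otimes\overline{\mathbb Q}_p$. By finite generation, it is defined over a finite extension of $\mathbb Q_p$.

We have $\phi_f\circ t=\lambda_f(t)\phi_f$ for $t\in\mathcal H$. By density, $\lambda_f$ extends continuously to $\mathbb T$, and this relation holds for all $t\in\mathbb T$.

The map $\phi_f^+=\phi_f+\phi_f\circ\iota$ factors through $M_Q$, and is nonzero by Eichler–Shimura. From $\sum_b\chi_D(b)f(z+b/D)=\sqrt D\,(f\otimes\chi_D)(z)$ we get
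$$\mu\phi_f(e_D)=c_k\sqrt D\,L(f\otimes\chi_D,k/2),\qquad \mu\phi_f^+(e_1)=2c_kL(f,k/2),\tag{4.1}$$
where $c_k=(i/2\pi)^{k/2}(k/2-1)!$.

**Proposition 4.2.** *Every admissible $f$, of any even weight $k$, satisfies*
$$\lambda_f(\mathcal L_E)^2\sqrt D\,L(f\otimes\chi_D,k/2)=\lambda_f(\mathcal L_{D,E})^2L(f,k/2).\tag{4.2}$$
*If $\varepsilon(f)=+1$ and $\lambda_f(J)\neq0$, then $L(f,k/2)\neq0$.*

*Proof.* Take $Q=N$. The linear form $\mu\phi_f$ is continuous and $T$-invariant. Scale it to be integral. Modulo any power of $p$, it then factors through some $\widetilde M_{TG_n}$. So it kills the element in Lemma 4.1(b). Now (4.1) and $\lambda_f(\eta)\neq0$ give (4.2).

For the last assertion, choose $E$ with $\lambda_f(\mathcal L_E)\neq0$. Apply (R1) with $S$ the set of primes dividing $2NpE$. It gives $D\in\mathcal D^+$, prime to $E$, for which the left side of (4.2) is nonzero. ∎

**Proof of Theorem C(1).** Take $p=2$, $N=1$ and $E=-7$. The field $\mathbb Q(\sqrt{-7})$ has class number one, and its CM point $x$ has $j(x)=-3375$. Here $V=\mathbb Z_2\langle1/j\rangle$.

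By Tate's theorem [Ta], a two-dimensional mod $2$ representation of $G_{\mathbb Q}$ unramified outside $2$ has trivial semisimplification. So, modulo the maximal ideal of $\overline{\mathbb Z}_2$, we have $a_\ell(f)\equiv0$ for all odd primes $\ell$. The Hecke relations give
$$\lambda_f(\mathbf F)\equiv\sum_{m\geq1\text{ odd}}q^{m^2}\equiv\Delta\equiv\Delta/E_4^3=1/j.$$
By the $q$-expansion principle, $\lambda_f(\mathcal L_{-7})\equiv1/j(x)\equiv1$. Proposition 4.2 applies. ∎

## 5. Counting with torsion modules

Let $H=G_m$ with $m\geq2$, and put $\Lambda_H=\mathbb Z_p[[H]]$. The group $H$ is uniform of dimension three. So $\Lambda_H$ is a Noetherian domain, and
$$\operatorname{gr}\mathbb F_p[[H]]=\mathbb F_p[X_1,X_2,X_3].$$
Here $X_i$ is the symbol of $h_i-1$, for topological generators $h_i$ of $H$ [DDMS, Chapter 7].

Call a finitely generated $\Lambda$-module $Y$ *torsion* if $\operatorname{Hom}_\Lambda(Y,\Lambda)=0$. Since $\operatorname{Hom}_\Lambda(Y,\Lambda)\cong\operatorname{Hom}_{\Lambda_H}(Y,\Lambda_H)$, this is equivalent to $Y$ being torsion over $\Lambda_H$. Sums over $k$ run over even $k\geq2$.

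**Lemma 5.1.** *If $Y$ is a finitely generated torsion $\Lambda_H$-module, then*
$$\dim\operatorname{Hom}_{G_n}(Y,\mathbb Q_p)=O(p^{2n}),\qquad\sum_{k\le X}\dim\operatorname{Hom}_H(Y,W_k)=O(X).$$

*Proof.* The module $Y$ is a quotient of a finite sum of modules $\Lambda_H/\Lambda_H\nu$ with $\nu\neq0$. It suffices to treat one of these. Since the targets have characteristic zero, we may assume $p\nmid\nu$. Let $\nu$ act on functions on $H$ by right translation.

The kernel of $\nu$ on $\mathbb F_p$-valued functions on $H/G_n$ is dual to $\mathbb F_p[H/G_n]/\mathbb F_p[H/G_n]\nu$. Its dimension is therefore at most
$$\dim\mathbb F_p[X_1,X_2,X_3]\big/\big(\operatorname{gr}\bar\nu,\ X_1^{p^{n-m}},X_2^{p^{n-m}},X_3^{p^{n-m}}\big)\le\deg(\operatorname{gr}\bar\nu)\,p^{2(n-m)}.$$
The inequality follows by counting monomials not divisible by the leading monomial of $\operatorname{gr}\bar\nu$. Reducing a saturated lattice modulo $p$, we obtain:

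$(*)$ *Let $U\subset C(H,\mathbb Q_p)$ be a finite-dimensional space killed by $\nu$. Suppose each $\mathbb Z_p$-valued element of $U$ is $G_n$-invariant modulo $p$. Then $\dim U=O(p^{2n})$, with a constant depending only on $\nu$.*

Taking for $U$ the kernel of $\nu$ on functions on $H/G_n$ gives the first bound.

For the second, let $U$ be spanned by the functions $h\mapsto v'(hv)$, where $k\le X$, $v\in\ker(\nu|W_k)$ and $v'\in W_k^*$. Then $\nu$ kills $U$. The $W_k$ are absolutely irreducible and pairwise non-isomorphic over $H$, so
$$\dim U=\sum_{k\le X}(k-1)\dim\ker(\nu|W_k).$$

Write the elements of $H$ as $\left(\begin{smallmatrix}1+p^mx&p^my\\p^mz&1\end{smallmatrix}\right)$ with $(x,y,z)\in\mathbb Z_p^3$. The cosets of $G_n$ are the classes of $(x,y,z)$ modulo $p^{n-m}$. For integral $X$, each element of $U$ is $\det^{-X}$ times a polynomial in $x,y,z$ of degree $\le2X$. Also $\det\equiv1\pmod p$.

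A $\mathbb Z_p$-valued polynomial of degree $\le 2X$ is a $\mathbb Z_p$-combination of products $\binom xa\binom yb\binom zc$ with $a,b,c\le2X$. By Lucas's theorem, its reduction modulo $p$ has period $p^{n-m}$ once $p^{n-m}>2X$. Taking the least such $n$ in $(*)$ gives $\dim U=O(X^2)$.

Hence $\sum_{X/2<k\le X}\dim\ker(\nu|W_k)=O(X)$. Summing over dyadic intervals finishes the proof. ∎

**Lemma 5.2.** *Let $0\neq\alpha\in\Lambda$ and $\epsilon=\pm1$. For large $X$,*
$$\sum_{k\le X,\ (-1)^{k/2}=\epsilon}\operatorname{rank}(\alpha|W_k)\gg X^2.$$

*Proof.* A finite normal subgroup of $G$ centralizes an open subgroup, so it is trivial. By [AB, Theorem A], this implies that $\mathbb F_p[[G]]$ is a prime ring. Hence $\Lambda$ is prime as well.

By Goldie's theorem, the nonzero ideal $\Lambda\alpha\Lambda$ contains a regular element $\beta$. Comparing ranks shows that $\Lambda/\Lambda\beta$ is $\Lambda_H$-torsion. So there is a nonzero $\nu\in\Lambda_H$ of the form $\sum_{i=1}^sa_i\alpha b_i$ with $a_i,b_i\in\Lambda$. Then
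$$s\cdot\operatorname{rank}(\alpha|W_k)\geq k-1-\dim\ker(\nu|W_k).$$
Now apply Lemma 5.1 to $\Lambda_H/\Lambda_H\nu$. ∎

## 6. Induction on the level

Let $\mathbf C(Q)$ denote Theorem C(2) for level $Q$. This statement does not involve $p$.

**Lemma 6.1.** *Let $Q\mid N$ and $a\geq0$, and suppose that $M_Q/JM_Q$ is torsion. Then there are $O(X)$ newforms $f$ of level dividing $Qp^a$ and weight $\le X$ with $\lambda_f(J)=0$.*

*Proof.* Put $H=G_{\max(a,2)}$. For such $f$ of weight $k$, the maps $\phi_f^+$ lie in $\operatorname{Hom}_H(M_Q/JM_Q,W_k)\otimes\overline{\mathbb Q}_p$. They are nonzero and have distinct eigensystems, so they are linearly independent. Apply Lemma 5.1. ∎

**Proposition 6.2.** *If $\mathbf C(Q)$ holds for all $Q\mid N$, then $M_Q/JM_Q$ is torsion for all $Q\mid N$.*

*Proof.* Keep $N$, $\mathbb T$ and $J$ fixed. Suppose that $Q$ is the least divisor of $N$ for which the conclusion fails. The involution $w$ acts on the nonzero torsion-free group $\operatorname{Hom}_\Lambda(M_Q/JM_Q,\Lambda)$. So this group contains some $\Phi\neq0$ with $\Phi\circ w=\epsilon\Phi$, where $\epsilon=\pm1$.

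Let $\mathcal U_k\subset\operatorname{Hom}_\Lambda(M_Q,W_k)\otimes\overline{\mathbb Q}_p$ be the span of the maps
$$x\longmapsto\Phi(tx)v\qquad(t\in\mathbb T,\ v\in W_k).$$
It is $\mathbb T$-stable and killed by $J$, and $w$ acts on it by $\epsilon$.

*Step 1: central periods vanish on $\mathcal U_k$.* The map $\Phi\circ t$ induces a map
$$\widetilde M_{TG_n}/J\widetilde M_{TG_n}\to\mathbb Z_p[TG_n\backslash G]$$
for every $n$. By Lemma 4.1(a), the measure $\Phi(t\eta e_1)\in\Lambda$ has zero pushforward to $T\backslash G$. The continuous function $\gamma\mapsto\mu(\gamma v)$ on $G$ is left $T$-invariant, so its integral against this measure vanishes. Thus
$$\mu\phi(\eta e_1)=0\qquad\text{for all }\phi\in\mathcal U_k.\tag{6.1}$$

*Step 2: $\mathcal U_k$ is large.* Choose $x_0$ with $\alpha=\Phi(x_0)\neq0$. Evaluation at $x_0$ shows that $\dim\mathcal U_k\geq\operatorname{rank}(\alpha|W_k)$. By Lemma 5.2,
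$$\sum_{k\le X,\ (-1)^{k/2}=\epsilon}\dim\mathcal U_k\gg X^2.\tag{6.2}$$

*Step 3: most of $\mathcal U_k$ is new.* By Eichler–Shimura, $\operatorname{Hom}_\Lambda(M_Q,W_k)\otimes\overline{\mathbb Q}_p$ is a semisimple Hecke module. It is the sum of one copy of $S_k(\Gamma_0(Q))$ and an Eisenstein part of dimension bounded independently of $k$.

The Eisenstein parts contribute $O(X)$ to (6.2). The old parts also contribute $O(X)$. Indeed, their eigensystems kill $J$ and have bounded multiplicity, and Lemma 6.1 applies to every proper divisor of $Q$ by minimality.

The eigenspace of a newform $f$ of level $Q$ is the line spanned by $\phi_f^+$. So there are $\gg X^2$ newforms $f$ of level $Q$ and weight $k\le X$ with $(-1)^{k/2}=\epsilon$ and $\phi_f^+\in\mathcal U_k$.

Each of these has $f|w=\epsilon f$, and hence $\varepsilon(f)=(-1)^{k/2}\epsilon=+1$. Each has $L(f,k/2)=0$, by (6.1) and (4.1). This contradicts $\mathbf C(Q)$. ∎

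**Proof of Theorem C(2).** We prove $\mathbf C(N')$ by induction on $N'$. The case $N'=1$ follows from Theorem C(1).

If $N'>1$, choose a prime $p\mid N'$ and write $N'=Np^a$ with $p\nmid N$. By induction, $\mathbf C(Q)$ holds for all $Q\mid N$. Apply Proposition 6.2 and Lemma 6.1 with this $p$. They show that only $O(X)$ newforms of level $N'$ and weight $\le X$ have $\lambda_f(J)=0$. Proposition 4.2 now gives $\mathbf C(N')$. ∎

Proposition 6.2 therefore applies unconditionally: *$M_N/JM_N$ is torsion for every $N$ and every prime $p\nmid N$.*

**Proof of Theorem C(3).** Let $n\geq2$, and let $\mathcal B_n$ be the set of forms being counted. By Proposition 3.2(b), $\lambda_g(J)=0$ for $g\in\mathcal B_n$. By (M1) and Lemma 5.1,
$$\sum_{g\in\mathcal B_n}\dim\pi_{g,p}^{G_n}=O(p^{2n}).$$
It suffices to show that each term is at least $\varphi(p^n)$.

Use the Kirillov model of $\pi_{g,p}$ for an additive character $\mathbf e$ with kernel $\mathbb Z_p$. The normalized new vector equals $1$ on $\mathbb Z_p^\times$. Its translate $v$ by $\operatorname{diag}(p^n,1)$ equals $1$ on $p^{-n}\mathbb Z_p^\times$. It is fixed by $TG_n$, because the conductor of $\pi_{g,p}$ divides $p^{2n}$.

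As $G_n$ is normal in $G$, the vectors $u(b)v:x\mapsto\mathbf e(bx)v(x)$, for $b\in\mathbb Z_p$, are fixed by $G_n$. Their restrictions to $p^{-n}\mathbb Z_p^\times$ span all functions of $x$ modulo $\mathbb Z_p$. That space has dimension $\varphi(p^n)$. ∎

## 7. Hida families

Return to the setting of Theorem A.

**Proof of Theorem A(2).** For all but finitely many $P$ of weight two, $\psi_P$ has conductor $p^n$ with $n\geq2$. For such $P$, the local component of $f_P$ at $p$ is a principal series with one unramified character and one character of conductor $p^n$. Hence $g=f_P^\dagger$ has level $Np^{2n}$.

Exactly two characters of $p$-power conductor, namely $\theta_P^{\pm1}$, twist $g$ to a newform with nontrivial Euler factor at $p$. So each Galois conjugate of $g$ arises from at most two conjugates of $f_P$. Also $\mathbb Q(f_P)$ contains the values of $\psi_P$, and hence contains $\mu_{p^{n-1}}$. Therefore
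$$[\mathbb Q(g):\mathbb Q]\geq\tfrac12[\mathbb Q(f_P):\mathbb Q]\geq\tfrac12\varphi(p^{n-1})\,d_P.$$

Suppose $r(g)\geq2$. By Proposition 3.2(b), all conjugates of $g$ have rank $\geq2$. Theorem C(3) gives $[\mathbb Q(g):\mathbb Q]=O(p^n)$. So $d_P$ is bounded in terms of $N$ and $p$. By (R5), there are only finitely many such $P$. ∎

Now let $K$ be imaginary quadratic, of discriminant $E$ prime to $Np$, with all primes dividing $N$ split. Apply Theorem A(2) to $\mathbf f$ and to the non-CM family $\mathbf f\otimes\chi_E$, which has tame level $NE^2$. Since $\chi_E(-Np^{2n})=-1$, the forms $f_P^\dagger$ and $f_P^\dagger\otimes\chi_E$ have opposite root numbers for $P$ as above. Thus
$$r(f_P^\dagger)+r(f_P^\dagger\otimes\chi_E)=1\quad\text{for all but finitely many }P\text{ of weight two}.\tag{7.1}$$

**Proof of Corollary B.** Under the stated hypotheses, Howard proves that (7.1) is equivalent to $\mathfrak Z$ being non-torsion [Ho2, §3, Corollary 5]. ∎

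**Proposition 7.1.** *Let $E\in\mathcal D^-$. Then $\lambda_{f_P^\dagger}(\mathcal L_E)\neq0$ for all but finitely many $P$ of even weight.*

*Proof.* The ring $\mathcal R[1/p]$ is a one-dimensional Noetherian domain. So a nonzero element of $\mathcal R$ vanishes at only finitely many $P$. In particular, the weight two points embed the compact ring $\mathcal R$ as a closed subring of $\prod_P\overline{\mathbb Q}_p$.

Define $\lambda_{\mathbf f}:\mathcal H\to\mathcal R$ by $t_\ell\mapsto a_\ell(\mathbf f)\Theta(\ell)^{-1}$. Then $P\circ\lambda_{\mathbf f}=\lambda_{f_P^\dagger}$ for all $P$ of even weight. The weight two points give a continuous map $\mathbb T\to\prod_P\overline{\mathbb Q}_p$, which sends the dense image of $\mathcal H$ into $\mathcal R$. Hence $\lambda_{\mathbf f}$ extends continuously to $\mathbb T$. By continuity, $P\circ\lambda_{\mathbf f}=\lambda_{f_P^\dagger}$ on $\mathbb T$ for all $P$ of even weight.

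By (7.1) and (3.1), $\lambda_{\mathbf f}(\mathcal L_E)$ is a nonzero element of $\mathcal R$. It therefore vanishes at only finitely many $P$. ∎

**Proof of Theorem A(1).** Combine Propositions 7.1 and 4.2. ∎

**Proof of Theorem A(3).** The discriminant $E$ of $K$ lies in $\mathcal D^-$. Let $h$ be a newform of level $N$ and weight $\kappa\geq4$. Consider the $p$-adic modular function of level $N$
$$F^{[p]}=\sum_{p\nmid m}m^{-\kappa/2}a_m(h)q^m.$$
The formula of Bertolini, Darmon and Prasanna states that
$$\sum_{\mathfrak a}F^{[p]}(x_N(\mathfrak a))=c\,\big(1-p^{-\kappa/2}a_p(h)+p^{-1}\big)\,\big\langle\log\operatorname{loc}_{\mathfrak p}\mathrm{AJ}_p(z_{h,K}),\ \omega_h\big\rangle.\tag{7.2}$$
Here $c\neq0$ and $\log$ is the Bloch–Kato logarithm. This is the case $j=\kappa/2-1$ of the calculation in [BDP1, §3]; see also [BDP1, Theorem 5.13]. The comparison of generalized and classical Heegner cycles is in [BDP2, §4]. For $N\le4$, the cycles and the calculation are taken with auxiliary prime-to-$p$ level structure, as usual.

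The function $\lambda_h(\mathbf F)$ is obtained from $F^{[p]}$ by removing the coefficients whose index is not prime to $N$. It is therefore a linear combination of the $F^{[p]}(q^d)$ with $d\mid N$. As in the proof of (3.3), the degeneracy maps only permute the ideal classes. Hence
$$\lambda_h(\mathcal L_E)=\prod_{\ell\mid N}\big(1-\ell^{-\kappa/2}a_\ell(h)\big)\sum_{\mathfrak a}F^{[p]}(x_N(\mathfrak a)).$$
Apply Proposition 7.1 to both choices of $\Theta$. It shows that the left side is nonzero for all but finitely many specializations $h$ of trivial character. For these $h$, (7.2) gives $\operatorname{loc}_{\mathfrak p}\mathrm{AJ}_p(z_{h,K})\neq0$. ∎

**Proof of Theorem A(4).** Zhang's formula [Zh, Corollary 0.3.2] states that $L'(h/K,\kappa/2)$ is a nonzero multiple of the height $\langle z_{h,K},z_{h,K}\rangle$. By part (3), $z_{h,K}\neq0$ for all but finitely many $h$. By (iv), its height is then nonzero.

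Since $L(h/K,s)=L(h,s)L(h\otimes\chi_E,s)$ has root number $-1$, we get $r(h)+r(h\otimes\chi_E)=1$. So $r(h)\le1$, and the functional equation gives $r(h)=(1-\varepsilon(h))/2$. ∎
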